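\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\rk}{{\rm rk}}
\newcommand{\rank}{{\rm rank}}
\newcommand{\ed}{{\rm ed}}
\newcommand{\trdeg}{{\rm trdeg}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\CG}{{\rm CG}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Rb}{{\mathbb R}}

\begin{document}

\title[Entropy of Sylvester rank functions]{Entropy of Sylvester rank functions and continuous free factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
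Guided by free entropy for von Neumann algebras, we define an entropy for Sylvester rank functions on algebras over an arbitrary field. It depends only on the rank completion. We use it to classify the completed limits of matrix rings over free skew fields: they form a family $\cR_r$, $0\le r\le\infty$, of pairwise non-isomorphic continuous factors, and the amplification of $\cR_r$ by $t$ is $\cR_{r/t^2}$. Thus over every field there is a continuous geometry in which intervals of different dimensions are never isomorphic. For $r>0$ the factor $\cR_r$ is prime and has no Cartan subalgebra, and $\cR_\infty$ is countably but not finitely generated.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction} \label{S-introduction}

A Sylvester rank function, in the sense of Malcolmson \cite{Malcolmson}, gives a ring a pseudometric and hence a completion. For algebras over a field, the rank functions with bounded denominators come from simple Artinian rings \cite[Theorem 7.12]{Schofield}. The continuous counterparts of simple Artinian rings are the \emph{continuous factors}, that is, the simple, von Neumann regular, left and right self-injective rings which are not Artinian. They coordinatize the continuous geometries of von Neumann \cite{vN} and are the algebraic analogues of ${\rm II}_1$ factors.

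Hung and Li \cite{HL} organized the comparison of matrices over a ring into the Malcolmson semigroup, whose states are the Sylvester rank functions. By \cite[Section 6]{HL}, this semigroup is $\Rb_{\ge0}$ for every continuous factor $R$. It therefore cannot tell two continuous factors apart. Neither can it tell $R$ from its \emph{amplification} $R^t=eM_N(R)e$, where $e$ is an idempotent of rank $t>0$. As for ${\rm II}_1$ factors, we call $\{t>0: R^t\cong R\}$ the \emph{fundamental group} of $R$.

The classical examples are von Neumann's factors $\CG(D)$, the completions of $\varinjlim M_{2^j}(D)$ for division rings $D$. Much of the work on the isomorphism problem shows that other constructions lead back to them. Von Neumann proved that the sequence of matrix sizes does not matter \cite{Halperin}, and Elek obtained $\CG(\mathbb C)$ from lamplighter groups \cite{Elek}. Ara and Claramunt showed that $\CG(K)$ is the only continuous factor which is a completion of an ultramatricial $K$-algebra \cite{AC}; see \cite{Jiang} for a recent continuation.

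For ${\rm II}_1$ factors there is also a rich non-uniqueness theory. Connes found factors with countable fundamental group \cite{Connes}, and Popa found factors with trivial fundamental group \cite{Popa}. Dykema and R\u{a}dulescu constructed the interpolated free group factors and showed that those with finite parameter are either all isomorphic or pairwise non-isomorphic \cite{Dykema,Radulescu}.

Here we construct the analogue of this last family in the rank metric, over any field $K$, and solve its isomorphism problem. Let $\cF_d$ be the free skew field over $K$ on $d$ variables. Replacing each variable by an $m\times m$ matrix of new variables embeds $M_n(\cF_d)$ into $M_{n'}(\cF_{d'})$ whenever $n'\ge mn$ and $d'\ge m^2d$. Iterating, we get the \emph{free chains} of Definition~\ref{D-chain}. The \emph{parameter} of a chain $(M_{n_j}(\cF_{d_j}))_j$ is $\lim_j d_j/n_j^2\in[0,\infty]$.

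\begin{theorem} \label{T-main}
Let $K$ be a field. For $0\le r\le\infty$, all free chains with parameter $r$ have the same completion $\cR_r$. It is a continuous factor with center $K$, and the following hold.
\begin{enumerate}
\item The rings $\cR_r$ and $\cR_s$ are isomorphic only if $r=s$.
\item $(\cR_r)^t\cong\cR_{r/t^2}$ for all $t>0$. Hence the fundamental group of $\cR_r$ is trivial for $0<r<\infty$, and is $\Rb_{>0}$ for $r=0,\infty$.
\item For $k\in\Nb$, the factor $\cR_r$ is generated by $k$ elements if $r<k-1$, and is not if $r>k-1$. In particular, $\cR_\infty$ is not finitely generated.
\item If $r>0$, then $\cR_r$ is prime and has no Cartan subalgebra, and it is not isomorphic to $\CG(D)$ for any division ring $D$.
\end{enumerate}
\end{theorem}

In (3), generation allows inverses and limits in the rank metric. The terms in (4) are defined in Section~\ref{S-structure}. For lattices, (2) has the following consequence.

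\begin{corollary} \label{C-geometry}
For every field $K$ there is an irreducible continuous geometry, whose dimensions fill $[0,1]$ and whose coordinate ring has center $K$, in which two intervals are isomorphic only if they have the same dimension. It can be taken separable when $K$ is countable.
\end{corollary}

The factors are distinguished by a number $h(R,\rk)$, which we define for every Sylvester rank function on a $K$-algebra. It counts the parameters of approximate $n\times n$ matrix representations up to conjugacy, on the scale $n^2$. Matrices of rank at most $\varepsilon n$ depend on at most $2\varepsilon n^2$ parameters, so this count passes to the completion. We show that $h(R^t)=h(R)/t^2$ for every continuous factor $R$ (Theorem~\ref{T-scaling}) and that $h(\cR_r)=r$ (Theorem~\ref{T-value}).

The idea of measuring spaces of matrix approximations is Voiculescu's \cite{Voiculescu}. Our definition is closest to the $1$-bounded entropy of Jung and Hayes \cite{Jung,Hayes}, with covering numbers replaced by the essential dimension of Buhler and Reichstein \cite{BR}. The vanishing theorem behind (4) follows the pattern of \cite{Voiculescu,Ge,Hayes}. Small balls of small size play the same role in sofic entropy \cite{Bowen,KL} and sofic dimension \cite{DKP}. The use of a scaling formula to obtain trivial fundamental group goes back to Gaboriau's work on cost \cite{Gaboriau}, and the rank metric was applied to $L^2$-invariants by Thom \cite{Thom}. Our argument relies on the rank metric and says nothing about the von Neumann algebras of free groups.

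Section~\ref{S-prelim} contains background. The entropy is introduced in Section~\ref{S-entropy}. In Section~\ref{S-free} we construct $\cR_r$ and prove the isomorphisms in Theorem~\ref{T-main}, and in Section~\ref{S-value} we compute $h(\cR_r)$. Parts (3) and (4) are proved in Section~\ref{S-structure}.

\section{Preliminaries} \label{S-prelim}

We fix a field $K$ and an algebraically closed extension $\Omega$ of infinite transcendence degree. Algebras and homomorphisms are over $K$, and are unital unless we say otherwise. We write $\rank$ for the integer rank of a matrix over a division ring, and $[m]$ for $\{1,\dots,m\}$.

\subsection{Sylvester rank functions and continuous factors}

A \emph{Sylvester rank function} on an algebra $R$ assigns a number $\rk(A)\ge0$ to each rectangular matrix $A$ over $R$ in such a way that $\rk(0)=0$, $\rk(1)=1$, $\rk(AB)\le\min(\rk(A),\rk(B))$, and
$$\rk\begin{bmatrix}A&C\\0&B\end{bmatrix}\ge\rk\begin{bmatrix}A&0\\0&B\end{bmatrix}=\rk(A)+\rk(B).$$
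We then call $(R,\rk)$ a \emph{ranked algebra}. The formula $\rk(a-b)$ defines a pseudometric on $R$, and the completion is again a ranked algebra. Matrix rings over $R$ carry the normalized rank function.

A subalgebra $T$ of $R$ is \emph{inverse-closed} if $a^{-1}\in T$ for each $a\in T$ which is invertible in $R$. A set $X$ \emph{generates} $R$ if no proper closed, inverse-closed subalgebra contains $X$.

For the following facts see \cite[Chapters 16, 19 and 21]{Goodearl} and \cite[Part II]{vN}.

\begin{proposition} \label{P-factor}
\leavevmode
\begin{enumerate}
\item A continuous factor $R$ has a unique Sylvester rank function, and is a complete metric space for it. Every $t>0$ is the rank of an idempotent matrix over $R$, and idempotents of equal rank are equivalent. Thus $R^t$ is a continuous factor, well defined up to isomorphism.
\item If a von Neumann regular ring has a unique Sylvester rank function, and this function takes arbitrarily small positive values, then the completion is a continuous factor.
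\item The lattice $L(R)$ of principal right ideals of a continuous factor is an irreducible continuous geometry, in which $aR$ has dimension $\rk(a)$. Each interval of dimension $t>0$ is isomorphic to $L(R^t)$. Continuous factors with isomorphic lattices are isomorphic as rings.
\end{enumerate}
\end{proposition}

\subsection{Rank ultraproducts}

Let $\omega$ be a free ultrafilter on $\Nb$, and let $n_i\in\Nb$ satisfy $\lim_\omega n_i=\infty$. The function $\lim_\omega\rank(A_i)/n_i$ is a Sylvester rank function on $\prod_iM_{n_i}(\Omega)$. The quotient $\cM$ by the ideal of elements of rank $0$ is called a \emph{rank ultraproduct}. Like every metric ultraproduct over $\Nb$, it is complete.

\begin{lemma} \label{L-lift}
Let $B$ be a finite-dimensional algebra. Every homomorphism $B\to\cM$ lifts to a sequence of possibly non-unital homomorphisms $B\to M_{n_i}(\Omega)$.
\end{lemma}
\begin{proof}
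Take linear lifts $\pi_i$. Let $V_i$ be the space of $v\in\Omega^{n_i}$ with $\pi_i(1)v=v$ and $\pi_i(a)\pi_i(b)v=\pi_i(ab)v$ for all $a,b\in B$. It is invariant under $\pi_i(B)$. Since the conditions need only be imposed on a basis of $B$, we have $\lim_\omega\dim(V_i)/n_i=1$. Keep $\pi_i$ on $V_i$, and replace it by $0$ on a complement.
\end{proof}

\subsection{Free fields}

An $n\times n$ matrix over a ring is \emph{full} if it is not the product of an $n\times(n-1)$ and an $(n-1)\times n$ matrix. Part (1) below is due to Cohn \cite[Chapter 7]{Cohn06}, \cite{Cohn95}. Part (2) goes back to Amitsur and Cohn; see \cite[Chapter 6]{Cohn95} and \cite{IQS}.

\begin{proposition} \label{P-free field}
\leavevmode
\begin{enumerate}
\item The universal localization $\cF_d$ of $K\langle x_1,\dots,x_d\rangle$ at all full matrices is a division ring, generated as such by $K$ and the variables. Its center is $K$ if $d\ne1$.
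\item A square matrix over $K\langle x_1,\dots,x_d\rangle$ is full if and only if its value at some point of $M_m(\Omega)^d$, for some $m$, is invertible.
\end{enumerate}
\end{proposition}

A tuple of matrices over $\Omega$ is \emph{generic} if its entries are algebraically independent over $K$. If $m$ is as in (2), then by taking direct sums we see that the matrix is invertible at every generic tuple whose size is a multiple of $m$.

The elements $e_{pq}$ and $x_se_{pq}$ of $M_n(\cF_d)$, where the $e_{pq}$ are the matrix units, will be called \emph{basic}.

\begin{lemma} \label{L-Lipschitz}
For each $a\in M_n(\cF_d)$ there is a constant $c(a)$ such that
$$\rk(\varphi(a)-\psi(a))\le c(a)\max_{g\ {\rm basic}}\rk(\varphi(g)-\psi(g))$$
for any two possibly non-unital homomorphisms $\varphi,\psi$ from $M_n(\cF_d)$ to a ranked algebra.
\end{lemma}
\begin{proof}
The elements which admit such a constant form a subalgebra containing the basic elements. It is inverse-closed, because
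\begin{align*}
\varphi(a^{-1})-\psi(a^{-1})={}&\varphi(a^{-1})(\psi(a)-\varphi(a))\psi(a^{-1})\\
&+\varphi(a^{-1})(\varphi(1)-\psi(1))+(\varphi(1)-\psi(1))\psi(a^{-1}).
\end{align*}
By Proposition~\ref{P-free field}(1) it is all of $M_n(\cF_d)$.
\end{proof}

\section{Entropy of a Sylvester rank function} \label{S-entropy}

In this section we define the entropy, show that it can be computed on generators, and determine its behavior under amplification.

The \emph{essential dimension} of a tuple $A\in M_n(\Omega)^k$ is
$$\ed(A)=\min_{g\in\GL_n(\Omega)}\trdeg_K K(gAg^{-1}),$$
where $K(gAg^{-1})$ is the field generated by the entries of the conjugated tuple. It does not decrease when the tuple is enlarged. A matrix of rank at most $l$ is the product of an $n\times l$ and an $l\times n$ matrix. Therefore
$$|\ed(A)-\ed(A')|\le2n\sum_{s=1}^k\rank(A_s-A'_s).$$

Now let $a$ be a $k$-tuple in a rank ultraproduct $\cM$, with lifts $A^{(i)}\in M_{n_i}(\Omega)^k$. By the last inequality, the number
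$$\ed(a)=\lim_\omega\ed(A^{(i)})/n_i^2$$
does not depend on the lifts, and
\begin{equation} \label{E-continuity}
|\ed(a)-\ed(a')|\le2\sum_{s=1}^k\rk(a_s-a'_s).
\end{equation}
Bringing the first matrix to Jordan form gives $\ed(A)\le n+(k-1)n^2$. Hence for $k\ge1$ we have
\begin{equation} \label{E-bound}
\ed(a)\le k-1.
\end{equation}
For $X\subseteq\cM$, let $h(X)$ be the supremum of $\ed(a)$ over the finite tuples $a$ in $X$. The empty tuple has essential dimension $0$.

\begin{definition} \label{D-entropy}
A \emph{model} of a ranked algebra $(R,\rk)$ is a homomorphism $\sigma$ from $R$ to a rank ultraproduct which preserves the rank of every matrix. The \emph{entropy} of $(R,\rk)$ is
$$h(R,\rk)=\sup_\sigma h(\sigma(R)),$$
where $\sigma$ runs over all models. It is $-\infty$ if there is no model. We write $h(R)$ when $\rk$ is understood.
\end{definition}

If $R$ has only one Sylvester rank function, then every homomorphism from $R$ to a rank ultraproduct is a model.

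\begin{proposition} \label{P-generator}
Let $X$ generate the ranked algebra $R$. Then $h(\sigma(R))=h(\sigma(X))$ for every model $\sigma$. Consequently, $h(R)\le k-1$ if $R$ is generated by $k\ge1$ elements, and $R$ has the same entropy as its completion.
\end{proposition}
\begin{proof}
By Zorn's lemma there is a set $Y\subseteq\cM$ which is maximal subject to $Y\supseteq\sigma(X)$ and $h(Y)=h(\sigma(X))$. It is closed by \eqref{E-continuity}.

Appending to a tuple of matrices a polynomial over $K$ in its members, or the inverse of one of them, leaves the essential dimension unchanged. An invertible element of $\cM$ has rank $1$, so it has invertible lifts. Thus the same statement holds for tuples in $\cM$, and by maximality $Y$ is an inverse-closed subalgebra. It follows that $\sigma^{-1}(Y)=R$, which proves the first assertion.

The second assertion now follows from \eqref{E-bound}. For the third, note that each model extends to the completion, because $\cM$ is complete.
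\end{proof}

The definition involves the field $K$. The next lemma lets us compare continuous factors as abstract rings.

\begin{lemma} \label{L-semilinear}
If $R$ and $S$ are continuous factors with center $K$ which are isomorphic as rings, then $h(R)=h(S)$.
\end{lemma}
\begin{proof}
A ring isomorphism $\theta:R\to S$ restricts to an automorphism of $K$, which extends to an automorphism $\gamma$ of $\Omega$. Acting on entries, $\gamma$ gives a ring automorphism of each rank ultraproduct which preserves $\rk$ and $\ed$. If $\sigma$ is a model of $S$, then $\gamma^{-1}\sigma\theta$ is $K$-linear and is a model of $R$. Hence $h(R)\ge h(S)$, and the situation is symmetric.
\end{proof}

\begin{lemma} \label{L-matrix}
For every ranked algebra $S$ and $N\in\Nb$, we have $h(M_N(S))\le h(S)/N^2$.
\end{lemma}
\begin{proof}
Let $\sigma$ be a model of $M_N(S)$. By Lemma~\ref{L-lift}, after a change of bases, the matrix units lift to the standard block matrix units of a corner $M_N(M_{m_i}(\Omega))$ of $M_{n_i}(\Omega)$, where $\lim_\omega Nm_i/n_i=1$. The upper left block defines a model $\tau$ of $S$, and $\sigma$ is $\tau$ applied to each entry.

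Let $x$ be a finite tuple in $M_N(S)$, and let $y$ list all entries of its members. Conjugating lifts of $\tau(y)$ by $g$ conjugates the corresponding lifts of $\sigma(x)$ by $\diag(g,\dots,g,1)$. Thus $\ed(\sigma(x))\le\ed(\tau(y))/N^2$.
\end{proof}

\begin{theorem} \label{T-scaling}
Let $R$ be a continuous factor which is a $K$-algebra. Then $h(R^t)=h(R)/t^2$ for all $t>0$. If moreover $R$ has center $K$ and $0<h(R)<\infty$, then the fundamental group of $R$ is trivial.
\end{theorem}
\begin{proof}
Put $H(t)=t^2h(R^t)$. Lemma~\ref{L-matrix} gives $H(Ns)\le H(s)$ for all $N\in\Nb$. To see that $H$ is constant, it is therefore enough to prove $H(s)\le H(t)$ for $s<t$.

Write $R^t=fM_N(R^s)f$, where $f=\diag(1,f')$ is an idempotent matrix over $R^s$ of rank $t/s$. Let $\sigma$ be a model of $R^s$ with matrix sizes $n_i$, and lift $\sigma(f')$ to idempotents $F_i'$ by Lemma~\ref{L-lift}. Applying $\sigma$ to entries gives a model $\sigma'$ of $R^t$ on the spaces $\Omega^{n_i}\oplus{\rm im}(F_i')$. Their dimensions $n_i'$ satisfy $\lim_\omega n_i'/n_i=t/s$.

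If $x$ is a tuple in $R^s$ and $\sigma(x)$ has lifts $A^{(i)}$, then the tuples $(A^{(i)}\oplus0,1\oplus0)$ represent a tuple in $\sigma'(R^t)$. We claim that $\ed(A\oplus0,1\oplus0)\ge\ed(A)$ for every tuple $A$ of matrices. Suppose that $g$ conjugates $(A\oplus0,1\oplus0)$ to a tuple over a field $L$. After a further conjugation over $L$, we may assume that $g$ commutes with $1\oplus0$. Then $g$ is block diagonal, and its first block conjugates $A$ to a tuple over $L$. This proves the claim, and so $H(t)\ge H(s)$.

The last assertion follows from Lemma~\ref{L-semilinear}.
\end{proof}

\section{Continuous free factors} \label{S-free}

The goal of this section is Theorem~\ref{T-unique}, which says that the completion of a free chain depends only on its parameter.

Let $m\in\Nb$, and let $\alpha:[n]\times[m]\to[n']$ and $\beta:[d]\times[m]^2\to[d']$ be injective maps. Consider the substitution $x_s\mapsto(x_{\beta(s,a,b)})_{a,b\in[m]}$. A full matrix is invertible at some tuple whose size is divisible by $m$. Cutting this tuple into blocks, we see from Proposition~\ref{P-free field}(2) that the substitution takes full matrices to full matrices. It therefore extends to a homomorphism $\cF_d\to M_m(\cF_{d'})$. We obtain a possibly non-unital homomorphism $M_n(\cF_d)\to M_{n'}(\cF_{d'})$ with
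$$e_{pq}\mapsto\sum_ae_{\alpha(p,a),\alpha(q,a)},\qquad x_se_{pq}\mapsto\sum_{a,b}x_{\beta(s,a,b)}e_{\alpha(p,a),\alpha(q,b)}.$$
We call it a \emph{standard embedding of multiplicity $m$}.

Such an embedding exists exactly when $mn\le n'$ and $m^2d\le d'$, and it multiplies $\rank$ by $m$. A composite of standard embeddings is standard, and the multiplicities multiply. Two standard embeddings with the same source, target and multiplicity differ by a permutation of the matrix indices and a permutation of the variables of the target.

\begin{definition} \label{D-chain}
A \emph{free chain} consists of algebras $A_j=M_{n_j}(\cF_{d_j})$, standard embeddings $A_j\to A_{j+1}$ of multiplicities $m_j$, and numbers $\nu_j>0$ such that
$$\nu_j=m_j\nu_{j+1},\qquad\nu_j\to0,\qquad\nu_jn_j\to1.$$
We regard the embeddings as inclusions and put $\rk=\nu_j\cdot\rank$ on $A_j$. The \emph{completion} of the chain is the completion of $\bigcup_jA_j$, and its \emph{parameter} is $r=\lim_j\nu_j^2d_j\in[0,\infty]$.
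\end{definition}

Both $\nu_jn_j$ and $\nu_j^2d_j$ are nondecreasing. The units of the $A_j$ converge to a unit of the completion, which is thus a ranked algebra.

For $0\le r\le\infty$ we single out one chain. For $j\ge0$ take $n_j=2^j$, $\nu_j=2^{-j}$ and $\alpha(p,a)=2(p-1)+a$. Take $d_j=\lfloor4^jr\rfloor$ if $r<\infty$, and $d_j=j4^j$ if $r=\infty$. The completion of this chain is the \emph{continuous free factor} $\cR_r$. A unital increasing union of simple Artinian rings is regular and has a unique Sylvester rank function. So $\cR_r$ is a continuous factor by Proposition~\ref{P-factor}(2). Note that $\cR_0=\CG(K)$.

For $r=0$ the next theorem reduces to von Neumann's uniqueness theorem \cite{Halperin,AC}. The proof is an approximate intertwining in the manner of Elliott \cite{Elliott}.

\begin{theorem} \label{T-unique}
The completion of every free chain with parameter $r$ is isometrically isomorphic to $\cR_r$.
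\end{theorem}
\begin{proof}
Let $(A_j,n_j,d_j,\nu_j)$ and $(A'_l,n'_l,d'_l,\nu'_l)$ be two free chains with parameter $r$, and let $R$ and $R'$ be their completions.

Fix $j$ and $0<\eta<1$, and put $m=\lfloor(1-\eta/2)\nu_j/\nu'_l\rfloor$. Then $\nu'_lmn_j\le1-\eta/2$. Also $(\nu_l')^2m^2d_j\le(1-\eta/2)^2\nu_j^2d_j$, and the right side is either $0$ or less than $r$. So for all large $l$ we have $mn_j\le n'_l$ and $m^2d_j\le d'_l$. Thus for all large $l$ there is a standard embedding $A_j\to A_l'$ whose multiplicity $m$ satisfies
\begin{equation} \label{E-multiplicity}
(1-\eta)\nu_j\le m\nu_l'\le\nu_j.
\end{equation}
This embedding does not increase $\rk$. The same holds with the two chains exchanged.

We use this to construct standard embeddings
$$C_1\xrightarrow{\varphi_1}C_2\xrightarrow{\varphi_2}C_3\xrightarrow{\varphi_3}\cdots,$$
where $C_1,C_3,\dots$ is a subsequence of $(A_j)$ and $C_2,C_4,\dots$ is a subsequence of $(A'_l)$. Let $G_i$ be the set of sums of distinct basic elements of $C_i$. Then $\varphi_i(G_i)\subseteq G_{i+1}$ and $G_i\subseteq G_{i+2}$. We shall arrange that
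\begin{equation} \label{E-triangle}
\rk(\varphi_{i+1}\varphi_i(g)-g)\le2^{-i}\qquad(g\in G_i).
\end{equation}

Once $C_i$ has been chosen, let $b_i$ be the number of its basic elements. Choose $\eta_i>0$ smaller than $2^{-i}/(4b_i)$ and than all earlier $\eta$'s. Then choose $C_{i+1}$ and $\varphi_i$ so that \eqref{E-multiplicity} holds with $\eta=\eta_i$.

Each map after the first is adjusted as soon as it is chosen, as follows. Let $m$, $m'$ and $M$ be the multiplicities of $\varphi_i$, of $\varphi_{i+1}$, and of the inclusion $C_i\subseteq C_{i+2}$. By \eqref{E-multiplicity},
$$(1-2\eta_i)M\le mm'\le M.$$
Restricting the data $\alpha,\beta$ of the inclusion from $[M]$ to $[mm']$ gives a standard embedding $\iota:C_i\to C_{i+2}$ of multiplicity $mm'$. Compose $\varphi_{i+1}$ with permutations of the indices and variables of $C_{i+2}$ so that $\varphi_{i+1}\varphi_i=\iota$.

For a basic element $g$ of $C_i$, the matrix $g-\iota(g)\in C_{i+2}$ is supported on an $M\times M$ block and vanishes on an $mm'\times mm'$ corner of that block. Its $\rank$ is thus at most $2(M-mm')\le4\eta_iM$. Since $\rk\le\rank/M$ on $C_{i+2}$, we get $\rk(g-\iota(g))\le4\eta_i$. Adding at most $b_i$ such estimates gives \eqref{E-triangle}.

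For $g\in G_i$, comparison with $\varphi_{i+2}\varphi_{i+1}\varphi_i(g)$ shows that
$$\rk(\varphi_{i+2}(g)-\varphi_i(g))\le2^{-i}+2^{-i-1}.$$
By Lemma~\ref{L-Lipschitz}, the maps $\varphi_i$ with $i$ odd therefore converge pointwise on $\bigcup_jA_j$. The limit is a homomorphism which does not increase $\rk$, so it extends to $\Phi:R\to R'$. In the same way the maps with $i$ even give $\Psi:R'\to R$. On $G_i$, the map $\varphi_i$ is within $2^{1-i}$ of the corresponding limit. Hence for $i$ odd and $g\in G_i$,
$$\rk(\Psi\Phi(g)-g)\le2^{1-i}+2^{-i}+2^{-i}.$$
Letting $i\to\infty$, we see that $\Psi\Phi$ fixes the basic elements of $C_1,C_3,\dots$. By Lemma~\ref{L-Lipschitz} and continuity, it is the identity of $R$. Likewise $\Phi\Psi$ is the identity of $R'$. As neither map increases $\rk$, both are isometric.
\end{proof}

\begin{corollary} \label{C-amplification}
$(\cR_r)^t\cong\cR_{r/t^2}$ for all $0\le r\le\infty$ and $t>0$.
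\end{corollary}
\begin{proof}
Let $(A_j)$ be the chain defining $\cR_r$, and take an integer $N\ge t$. Let $p_j$ be the sum of the first $\lfloor2^jt\rfloor$ diagonal matrix units of $M_N(A_j)=M_{2^jN}(\cF_{d_j})$. The $p_j$ increase to an idempotent matrix $p$ over $\cR_r$ of rank $t$, and the union of the algebras $p_jM_N(A_j)p_j$ is dense in $pM_N(\cR_r)p$. For large $j$ these algebras form a free chain with $\nu_j=2^{-j}/t$. Its parameter is $r/t^2$.
\end{proof}

\begin{proposition} \label{P-center}
The center of $\cR_r$ is $K$.
\end{proposition}
\begin{proof}
Let $z$ be central. Choose $a\in A_j=M_n(\cF_d)$ with $\rk(z-a)<1/10$, taking $j$ so large that $n\ge4$ and $d\ne1$. Then $\rank(ab-ba)\le n/5$ for all $b\in A_j$.

Let $a$ act on the right vector space $\cF_d^n$. Choose $v_1,\dots,v_l$, with $l$ maximal, such that $v_1,av_1,\dots,v_l,av_l$ are linearly independent, and let $T$ be the span of these $2l$ vectors. There is $b\in A_j$ which kills every $v_i$ and fixes every $av_i$. Then $(ba-ab)v_i=av_i$, so $l\le n/5$.

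Let $T'$ be a complement of $T$, and let $\pi$ be the projection onto $T'$ along $T$. By the maximality of $l$, we have $\pi av\in v\cF_d$ for all $v\in T'$. Since $\dim T'\ge2$, it follows that $\pi a$ acts on $T'$ as a central scalar $\lambda\in K$. Thus $(a-\lambda)T'\subseteq T$, and $\rank(a-\lambda)\le4l\le4n/5$. Therefore $\rk(z-\lambda)<1$. A nonzero central element of a simple ring is invertible, so $z=\lambda$.
\end{proof}

\section{Entropy of the continuous free factors} \label{S-value}

In this section we recover $r$ from $\cR_r$. We write $A_j=M_{2^j}(\cF_{d_j})$ for the chain defining $\cR_r$.

\begin{theorem} \label{T-value}
$h(\cR_r)=r$ for all $0\le r\le\infty$.
\end{theorem}

The lower bound comes from generic matrices, through the following lemma.

\begin{lemma} \label{L-generic}
Let $X\in M_m(\Omega)^d$ be generic. The tuple in $M_N(\Omega)\otimes M_m(\Omega)$ formed by all $e_{pq}\otimes1$ and all $1\otimes X_s$ has essential dimension at least $(d-1)m^2$.
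\end{lemma}
\begin{proof}
Suppose that $g$ conjugates the tuple to one over a field $L$ with $K\subseteq L\subseteq\Omega$. Any two unital $L$-algebra embeddings of $M_N(L)$ into $M_{Nm}(L)$ are conjugate over $L$. So we may assume that $g$ commutes with all $e_{pq}\otimes1$, that is, $g=1\otimes g_0$. The entries of $X$ then lie in the field generated by $L$ and the $m^2$ entries of $g_0$. Hence $dm^2\le\trdeg_KL+m^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-value}]
Let $\sigma$ be a model of $\cR_r$. By Lemma~\ref{L-matrix} and Proposition~\ref{P-generator},
$$h(\sigma(A_j))\le h(\cF_{d_j})/4^j\le d_j/4^j\le r.$$
The increasing union of the $A_j$ generates $\cR_r$, so $h(\cR_r)\le r$.

For the reverse inequality, put $P_j=M_{2^j}(K\langle x_1,\dots,x_{d_j}\rangle)\subseteq A_j$, and note that $P_j\subseteq P_{j+1}$. For each $i$, evaluation at a generic tuple of size $i!$ gives a homomorphism
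$$\pi_i:P_i\to M_{n_i}(\Omega),\qquad n_i=2^i\,i!.$$
For $j\le i$, the restriction of $\pi_i$ to $P_j$ is evaluation at a $d_j$-tuple of size $2^{i-j}i!$. This tuple is again generic, because a standard embedding uses each variable of its target at most once.

Let $\cM$ be a rank ultraproduct of the $M_{n_i}(\Omega)$. The $\pi_i$ define a homomorphism $\sigma:\bigcup_jP_j\to\cM$. For fixed $j$, each full matrix over $K\langle x_1,\dots,x_{d_j}\rangle$ is invertible at the generic tuples of size $2^{i-j}i!$ for all large $i$. By the universal property of $\cF_{d_j}$, the restriction of $\sigma$ to $P_j$ extends to $A_j$. These extensions are compatible by Lemma~\ref{L-Lipschitz}. Since $\bigcup_jA_j$ has a unique Sylvester rank function, they define a model of $\bigcup_jA_j$, which extends to a model $\sigma$ of $\cR_r$.

Applying Lemma~\ref{L-generic} with $N=2^j$ and $m=n_i/2^j$, we get $h(\sigma(A_j))\ge(d_j-1)/4^j$. Letting $j\to\infty$ gives $h(\cR_r)\ge r$.
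\end{proof}

Theorem~\ref{T-main}(1) follows from Theorem~\ref{T-value}, Proposition~\ref{P-center} and Lemma~\ref{L-semilinear}. Together with Corollary~\ref{C-amplification} it gives Theorem~\ref{T-main}(2).

\begin{proof}[Proof of Corollary~\ref{C-geometry}]
Take $L(\cR_1)$. By Proposition~\ref{P-factor}(3) and Corollary~\ref{C-amplification}, an isomorphism between intervals of dimensions $s,t>0$ yields a ring isomorphism $\cR_{1/s^2}\cong\cR_{1/t^2}$. Hence $s=t$. If $K$ is countable, then the right ideals generated by single elements of $\bigcup_jA_j$ form a countable dense subset of $L(\cR_1)$.
\end{proof}

\section{Generators and indecomposability} \label{S-structure}

It remains to prove parts (3) and (4) of Theorem~\ref{T-main}. By Proposition~\ref{P-generator} and Theorem~\ref{T-value}, if $k$ elements generate $\cR_r$ then $r\le k-1$. For the converse we pack generators of a corner into the entries of a few matrices, a device familiar from ${\rm II}_1$ factors \cite{DSSW}.

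\begin{proposition} \label{P-generate}
If $k\in\Nb$ and $r<k-1$, then $\cR_r$ is generated by $k$ elements.
\end{proposition}
\begin{proof}
We first show that for $s<\infty$ the factor $\cR_s$ is generated by $\lfloor s\rfloor+8$ elements. Let $(A_j)$ be its defining chain, with matrix units $e_{pq}^{(j)}$. The idempotents $p_j=e_{22}^{(j)}$, $j\ge1$, are pairwise orthogonal, and $p_j=e^{(j+1)}_{33}+e^{(j+1)}_{44}$. At most three variables of $A_j$ are not used by the embedding of $A_{j-1}$. Call them $x_{j,1},x_{j,2},x_{j,3}$, padding with zeros if there are fewer. The following series over $j\ge1$ converge:
\begin{gather*}
u=\sum e_{12}^{(j)},\qquad v=\sum e_{21}^{(j)},\qquad u'=\sum e_{32}^{(j+1)},\qquad v'=\sum e_{23}^{(j+1)},\\
y_l=\sum x_{j,l}\,p_j\quad(l=1,2,3).
\end{gather*}
Let $T$ be a closed, inverse-closed subalgebra containing these seven elements, $p_1$, and the $\lfloor s\rfloor$ variables of $A_0$. Since $v'p_ju'=p_{j+1}$, it contains every $p_j$. Hence it contains $up_j=e_{12}^{(j)}$, $p_jv=e_{21}^{(j)}$ and $y_lp_j=x_{j,l}p_j$. We have $A_0\subseteq T$. If $A_{j-1}\subseteq T$, then $T$ contains all basic elements of $A_j$, and so $A_j\subseteq T$. Thus $T=\cR_s$.

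Now let $r<k-1$, so that $k\ge2$. By Corollary~\ref{C-amplification} we have $\cR_r\cong M_N(\cR_{rN^2})$. Take $N\ge2$ so large that
$$rN^2+8\le(N-1)^2+(k-2)N^2.$$
Put $z_1=\sum_{p<N}e_{p,p+1}$. Let $z_2$ have $(N,1)$ entry equal to $1$, and all other entries of its last row and first column equal to $0$. Fill the remaining entries of $z_2$, and the entries of $z_3,\dots,z_k$, with a generating set of $\cR_{rN^2}$. Then $z_1^{N-1}z_2=e_{11}$ and $z_2e_{11}=e_{N1}$, while $z_1^{N-p}e_{N1}z_1^{q-1}=e_{pq}$. So the algebra generated by $z_1,\dots,z_k$ contains the matrix units and all the chosen entries, and these $k$ elements generate $\cR_r$.
\end{proof}

A \emph{$\delta$-partition} in a ranked algebra is a finite family of orthogonal idempotents, each of rank at most $\delta$, whose sum is $1$. A subalgebra is \emph{diffuse} if it contains a $\delta$-partition for every $\delta>0$. Following the usage for ${\rm II}_1$ factors, we call a continuous factor $R$ \emph{prime} if it is not generated by two commuting diffuse subalgebras. By a \emph{Cartan subalgebra} we mean a diffuse commutative subalgebra $P$ such that $R$ is generated by $P$ and the units $u$ with $uPu^{-1}=P$. We do not require $P$ to be maximal commutative.

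\begin{theorem} \label{T-vanishing}
Let $R$ be a continuous factor which is a $K$-algebra. Then $h(R)\le0$ in each of the following cases:
\begin{enumerate}
\item $R$ is not prime;
\item $R$ has a Cartan subalgebra;
\item for every finite $X\subseteq R$ and $\delta>0$ there is a $\delta$-partition $(e_s)$ with $\rk(x-\sum_se_sxe_s)\le\delta$ for all $x\in X$.
\end{enumerate}
\end{theorem}

All three cases rest on one estimate.

\begin{lemma} \label{L-partition}
Let $a$ be a finite tuple in a rank ultraproduct $\cM$, and let $e=(e_1,\dots,e_N)$ and $f=(f_1,\dots,f_N)$ be $\delta$-partitions in $\cM$. Then $\ed(e)=0$. If $b\in\cM$ satisfies $b=\sum_sf_sbe_s$, then
$$\ed(a,e,f,b)\le\ed(a,e,f)+\delta.$$
\end{lemma}
\begin{proof}
By Lemma~\ref{L-lift}, $e$ lifts to families of orthogonal idempotent matrices. These can be diagonalized simultaneously, so $\ed(e)=0$.

For the inequality, choose lifts $A,E,F$ of $a,e,f$, and a lift $B$ of $b$ in the image of the linear map $T\mapsto\sum_sF_sTE_s$. Conjugate so that $(A,E,F)$ is defined over a field $L$ of the least possible transcendence degree. The image of this map then has a basis defined over $L$, and its dimension is at most $\sum_s\rank(E_s)\rank(F_s)$. Adjoining the coordinates of $B$ in that basis raises the transcendence degree by at most this number. Finally, $\sum_s\rk(e_s)\rk(f_s)\le\delta$.
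\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-vanishing}]
Fix a model and identify $R$ with its image. By Lemma~\ref{L-partition}, a $k$-tuple which commutes with a $\delta$-partition has essential dimension at most $k\delta$. In particular, $h(X)=0$ for every subset $X$ which commutes with a diffuse subalgebra.

(1). Let $P$ and $Q$ be commuting diffuse subalgebras which generate $R$. Every tuple in $P$ has essential dimension $0$. Let $x$ be a tuple in $P$, let $y$ be a $k$-tuple in $Q$, and let $e$ be a $\delta$-partition in $P$. By Lemma~\ref{L-partition},
$$\ed(x,y)\le\ed(x,e)+k\delta=k\delta.$$
Thus $h(P\cup Q)=0$, and Proposition~\ref{P-generator} applies.

(2). Let $P$ be a Cartan subalgebra. Again every tuple in $P$ has essential dimension $0$. Let $x$ be a tuple in $P$, let $u_1,\dots,u_k$ be units normalizing $P$, and let $e$ be a $\delta$-partition in $P$. Each $f^{(l)}=u_leu_l^{-1}$ is a $\delta$-partition in $P$, and $u_l=\sum_sf^{(l)}_su_le_s$. Hence
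$$\ed(x,u_1,\dots,u_k)\le\ed(x,e,f^{(1)},\dots,f^{(k)})+k\delta=k\delta.$$
We conclude as in (1).

(3). By \eqref{E-continuity} and the first paragraph, every $k$-tuple in $R$ has essential dimension at most $3k\delta$, for every $\delta>0$.
\end{proof}

For a division ring $D$, each subring $M_{2^j}(D)$ of $\CG(D)$ commutes with a $\delta$-partition for every $\delta>0$. So $\CG(D)$ satisfies condition (3) of Theorem~\ref{T-vanishing}. This condition is preserved by ring isomorphisms, because the rank function is unique. Theorem~\ref{T-main}(4) now follows from Theorems~\ref{T-value} and \ref{T-vanishing}, and the proof of Theorem~\ref{T-main} is complete.

Our methods do not settle the following two questions.

\begin{question}
Which subgroups of $\Rb_{>0}$ are fundamental groups of countably generated continuous factors?
\end{question}

\begin{question}
For $k\ge2$, is $\cR_{k-1}$ generated by $k$ elements?
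\end{question}

\end{document}
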